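\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{teo}{Theorem}[section]
\newtheorem{cor}[teo]{Corollary}
\newtheorem{prop}[teo]{Proposition}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\Frob}{\mathrm{Frob}}
\newcommand{\ad}{\mathrm{ad}^0}
\newcommand{\tr}{\mathrm{tr}\,}

\title{Infinitely many non-CM Hilbert newforms\\ of partial weight one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A Hilbert newform has partial weight one if some, but not all, of its weights equal $1$. Apart from CM forms, the known examples come from isolated computer calculations. We prove that there are infinitely many non-CM examples up to twist, even over a fixed field and in a fixed weight: weight $(2,1)$ over $\Q(\sqrt2)$ and $\Q(\sqrt5)$, and weight $(2,1,1)$ over $\Q(\zeta_7)^+$. They are attached to fibres of hypergeometric families that are residually dihedral at a suitable split prime. The link is a modularity lifting theorem that allows weight $1$ at some places and has no parity condition. For weights that are all odd, the question remains open.
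\end{abstract}

\section{Classicality of $p$-adic eigenforms}

We begin with a criterion for a $p$-adic form to be classical. In this section and the next, $F$ is a totally real field of degree $d>1$ and narrow class number $1$, and $p\geq7$ is a prime that splits completely in $F$.

Fix $\overline{\Q}_p\cong\mathbb C$. The places $v\mid p$ then correspond to the embeddings $\sigma_v$ of $F$, whether $p$-adic or real. A weight is a vector $k=(k_v)$ of integers, with no parity condition, and $x^k=\prod\sigma_v(x)^{k_v}$. Let $\OO$ be the ring of integers of a large finite extension of $\Q_p$, with uniformizer $\varpi$.

We use forms on $\Gamma_1(N)\subset\SL_2(\OO_F)$, with $N\geq4$ an integer prime to $p$. After choosing a totally positive generator of the different, we index their expansions $\sum a(\nu)q^\nu$ by $\nu\in\OO_F$. For a totally positive prime element $\lambda\nmid N$, the Hecke operator is
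\begin{equation}\label{hecke}
T_\lambda=U_\lambda+\lambda^{k-1}\langle\lambda\rangle V_\lambda .
\end{equation}
Here $U_\lambda$ replaces $a(\nu)$ by $a(\lambda\nu)$, and $V_\lambda$ replaces $q^\nu$ by $q^{\lambda\nu}$. Since the narrow class number is $1$, a cuspidal eigenform generates a cuspidal representation of $\GL_2(\mathbb A_F)$. For $v\mid p$ we fix a totally positive generator $\pi_v$ of $v$ and write $T_v,U_v,V_v$ for its operators.

Let $X/\OO$ be the moduli scheme of principally polarized Hilbert--Blumenthal abelian varieties with $\mu_N$-level structure, and put $\omega^k=\bigotimes\omega_v^{k_v}$. A $p$-adic form of weight $k$ is a section of $\omega^k$ over the formal ordinary locus. Formula (\ref{hecke}) defines $T_v$ on these forms when $k_v\geq1$.

\begin{teo}\label{classical}
Let $f$ be a $p$-adic form over $\OO$ of weight $k$, with all $k_v\geq1$, and with character $\chi_0$ modulo $N$. Assume that for every $v\mid p$:\\
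1) $T_vf=a_vf$ for some $a_v\in\OO$;\\
2) if $k_v\geq2$, then $a_v$ is a unit;\\
3) if $k_v=2$, then $a_v^2\not\equiv\chi_0(\pi_v)\pi_v^{k-1}/p \pmod\varpi$.\\
Then $f$ is a classical form of weight $k$ on $\Gamma_1(N)$.
\end{teo}

Remark: When all $k_v\geq2$, this is a form of Hida's control theorem. When $k_v=1$, it takes the place of the gluing argument of Buzzard and Taylor [BT]. Working modulo powers of $p$ is in the spirit of Calegari's treatment of weight one over $\Q$ in [C].\\

Proof: Fix $v$ and drop it from $\pi_v,T_v,U_v,V_v,a_v$. We use the following standard facts (see [R], [AG] and [H, Ch.~4]).

(a) $X$ is smooth and its special fibre $\bar X$ is irreducible. The non-ordinary locus is the union of the divisors $D_w$, $w\mid p$, of the partial Hasse invariants $h_w\in H^0(\bar X,\omega_w^{p-1})$. These divisors are reduced.

(b) Division by the canonical subgroup of $A[v]$ gives an endomorphism $\Phi$ of the ordinary locus. We normalize it so that $V$ is the pullback and $U$ is $1/p$ times the trace along $\Phi$. Both operators are integral and commute with the diamond operators. Also $V$ is multiplicative, and
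\begin{equation}\label{proj}
U(g\cdot Vs)=(Ug)\,s
\end{equation}
for local sections $g,s$ of any weights.

(c) Modulo $\varpi$, the map $\Phi$ extends to a homeomorphism of $\bar X$, the partial Frobenius. One has $\Phi^*\omega_v=\omega_v^p$, $\Phi^*\omega_w=\omega_w$ for $w\neq v$, and $\Phi^*D_v=pD_v$. In weight $l$, the section $Vg$ equals $\Phi^*g/h_v^{l_v}$ up to a nonzero constant.

(d) After inverting $p$, the operator $T$ is given by the correspondence $X_0(v)$, whose two projections to $X$ are finite and flat.\\

Let $B$ be the semilocal ring of $X$ at the generic points of $D_v$. For a weight $l$ with $l_v\geq1$, let $M_l$ be the free $B$-module of sections of $\omega^l$, and $M_l'$ its localization at the prime $(\varpi)$.

The generic points of $D_v$ have the same preimages under the two projections in (d), since supersingularity at $v$ is invariant under isogeny. Hence $TM_l\subset M_l[1/p]$. By (\ref{hecke}) and (b), $T$ is integral at $(\varpi)$. Therefore
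\begin{equation}\label{stable}
TM_l\subset M_l .
\end{equation}

For a rational section $g$ on $\bar X$, let $m(g)$ be its largest pole order along the components of $D_v$. Call $g$ regular if $m(g)\leq0$. By (c),
\begin{equation}\label{poleV}
m(Vg)=p\,m(g)+l_v .
\end{equation}
Suppose $g$ is regular of weight $l$. Then (\ref{hecke}) and (\ref{stable}) give, modulo regular sections,
\begin{equation}\label{Ureg}
Ug\equiv0\quad\text{if }l_v\geq2,\qquad
Ug\equiv-\pi^{l-1}\langle\pi\rangle Vg\quad\text{if }l_v=1 .
\end{equation}
Now let $m(g)\geq1$, let $j=\lceil m(g)/p\rceil$, and let $z\in B/\varpi$ be an equation of $D_v$. Then $g=g_0V(z^{-j})$ with $g_0$ regular, so $Ug=z^{-j}Ug_0$. This gives
\begin{equation}\label{poleU}
m(Ug)\leq j\quad\text{if }l_v\geq2,\qquad m(Ug)\leq j+1\quad\text{if }l_v=1 .
\end{equation}

We show by induction on $n$ that the image of $f$ in $M_k'/\varpi^n$ lies in $M_k/\varpi^n$. Write $f\equiv f_1+\varpi^ng \pmod{\varpi^{n+1}}$, with $f_1\in M_k$ and $g\in M'_k/\varpi$. The module $M'_k/M_k$ has no $\varpi$-torsion. So, by (\ref{stable}), both $(T-a)g$ and $(\langle\pi\rangle-\chi_0(\pi))g$ are regular. We must show that $g$ is regular. Suppose that $m=m(g)\geq1$.

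If $k_v=1$, then (\ref{poleV}) and (\ref{poleU}) give $m(Tg)=pm+1>m$. This is impossible, since $(T-a)g$ is regular.

If $k_v\geq2$, then $Ug\equiv ag$ with $a$ a unit, so (\ref{poleU}) forces $m=1$. Let $s$ generate $\omega_v$ over $B/\varpi$. By (c), $Vs$ has a simple pole along every component of $D_v$. Thus $g=g_0Vs$, where $g_0$ is regular and its weight is $k$ lowered by $1$ at $v$.

For $k_v\geq3$, the section $Ug=(Ug_0)s$ is regular. Then $g$ is regular too, a contradiction.

For $k_v=2$, put $c_1=\pi^{k-1}/\sigma_v(\pi)$ and $c_2=\sigma_v(\pi)/p$. These are the constants in (\ref{Ureg}) for $g_0$ and $s$. Applying (\ref{proj}) and (\ref{Ureg}) twice, we get
\[
Ug\equiv-c_1\,s\,V(\langle\pi\rangle g_0),\qquad
U^2g\equiv c_1c_2\,(\langle\pi\rangle Vs)(\langle\pi\rangle g_0)
=\frac{\pi^{k-1}}{p}\langle\pi\rangle g .
\]
So $(a^2-\chi_0(\pi)\pi^{k-1}/p)\,g$ is regular, contrary to condition 3).

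Thus $f$ modulo $\varpi^n$ is regular at the generic points of every $D_v$. The scheme $X\otimes\OO/\varpi^n$ is Cohen--Macaulay, so $f$ extends over it. By the Koecher principle [R], it extends over a toroidal compactification. The theorem on formal functions now shows that $f\in H^0(X,\omega^k)$.\\

\section{Modularity in partial weight one}

Frobenius elements are geometric, and the Artin map sends uniformizers to them. The cyclotomic character $\varepsilon$ of $F_v^\times=\Q_p^\times$ is then the identity on units, and $\varepsilon(p)=1$. A cohomological weight is one whose entries are at least $2$ and have the same parity.

\begin{teo}\label{lifting}
Let $k$ be a weight whose entries are positive and not all equal. Let $\rho:G_F\to\GL_2(\OO)$ be continuous, totally odd and unramified almost everywhere, with determinant $\psi$ of finite order. Assume:\\
1) $\bar\rho|_{G_{F(\zeta_p)}}$ is absolutely irreducible, and $\bar\rho$ comes from a nearly ordinary cusp form of cohomological weight;\\
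2) for every $v\mid p$,
\[
\rho|_{G_{F_v}}\cong\begin{pmatrix}\chi_v&*\\0&\chi_v'\end{pmatrix},
\]
where $\delta_v=\chi_v/\chi_v'$ is an unramified twist of $\varepsilon^{k_v-1}$ and $\bar\delta_v\neq1,\bar\varepsilon$;\\
3) this extension splits whenever $k_v=1$.\\
Then there is a cuspidal eigenform $\sum a(\nu)q^\nu$ of weight $k$, with $a(1)=1$, level $N$ prime to $p$ and some character $\chi_0$, such that
\begin{equation}\label{match}
\frac{a(\lambda)^2}{\chi_0(\lambda)\lambda^{k-1}}=
\frac{(\tr\rho(\Frob_\lambda))^2}{\det\rho(\Frob_\lambda)}\qquad(\lambda\nmid Np).
\end{equation}
\end{teo}

Remark: For weights of mixed parity, it is the projective representation that is canonically attached to a form (see [P], [DLP]). This explains the shape of (\ref{match}).\\

Remark: The strategy of producing one ordinary $p$-adic form for each ordering of the local characters is due to [BT]. It was developed in parallel weight one by Kassaei, Sasaki, Tian, Pilloni and Stroh; see [K] and [PS]. The use of finiteness together with a dimension bound in Step 1 is the method of Khare and Wintenberger [KW].\\

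Proof: We need two results of Geraghty and Thorne. They hold for $p\geq7$ under condition 1).

(A) A lift of $\bar\rho$ with determinant $\psi$ is modular if it is unramified almost everywhere and, at each $v\mid p$, potentially semistable and ordinary with distinct Hodge--Tate weights.

(B) Fix a finite ramification set, distinct Hodge--Tate weights, and a finite extension of each $F_v$. At $v\mid p$, impose the reduced $\OO$-flat lifting ring of the lifts with these weights that become semistable and ordinary over that extension. Then the global deformation ring with determinant $\psi$ is finite over $\OO$.

These are [BLGGT, Theorems 2.4.1 and 2.4.2]. The second is stated there over a CM field. As usual, one restricts to a suitable solvable CM extension and applies [BLGGT, Lemma 1.2.3].\\

{\it Step 1: approximation by modular representations.} Choose $N$ divisible by the primes away from $p$ where $\rho$ ramifies. Let $R$ classify the deformations of $\bar\rho$ that have determinant $\psi$, are unramified outside $Np$, and have at each $v\mid p$ a stable line lifting the line of $\bar\chi_v$. This line is unique because $\bar\delta_v\neq1$. The characters on these lines make $R$ an algebra over
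\[
\Lambda=\OO\Big[\!\Big[\prod_v(1+p\Z_p)\Big]\!\Big],
\]
and $\rho$ gives a point $x:R\to\OO$.

Since $\bar\delta_v\neq\bar\varepsilon$, we have $H^2(F_v,\bar\delta_v)=0$. So the local problem at $v$ is unobstructed, and it remains so if we fix the character of the line on inertia. Without that constraint, its tangent space has dimension $h^0(F_v,\ad\bar\rho)+2$.

In the Greenberg--Wiles formula, each $v\mid p$ thus contributes $2$ and each real place contributes $-1$. Each $w\mid N$ contributes $h^2(F_w,\ad\bar\rho)$, which bounds the number of local relations at $w$. By [B], $R$ has a presentation over $\OO$ with at least $d$ more generators than relations. Every component of $R$ therefore has dimension at least $d+1=\dim\Lambda$.

For $u\in1+p\Z_p$ we have $\chi_v(u)=\eta_v(u)u^{(k_v-1)/2}$, with $\eta_v$ of finite order. Choose positive integers $m_{v,n}$ tending to $(k_v-1)/2$ in $\Z_p$. The characters $\eta_v(u)u^{m_{v,n}}$ define points $y_n$ of $\Lambda$ that tend to $y=x|_\Lambda$.

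The local lifting rings in weight $y_n$ are formally smooth over $\OO$. Their points are ordinary with Hodge--Tate weights $\pm m_{v,n}$, and become semistable over a fixed extension. By (B), $R\otimes_{\Lambda,y_1}\OO$ is finite over $\OO$. Hence $R$ is finite over $\Lambda$.

Let $R'$ be the quotient of $R$ by a minimal prime contained in $\ker x$. The dimension bound gives $\Lambda\subset R'$. Take $b\in R'$ separating the points above $y$. Since $\Lambda$ is normal, $\Lambda[b]=\Lambda[Z]/(P)$ with $P$ monic. By continuity of roots and lying over, there are points $x_n$ of $R'$ above $y_n$ with $x_n(b)\to x(b)$.

These points have bounded degree, so we may enlarge $\OO$ to contain all their values. By compactness and the choice of $b$, a subsequence tends to $x$, uniformly on $R$. By (A), $x_n$ comes from a cuspidal representation $\Pi_n$ of weight $(2m_{v,n}+1)_v$ and central character $\psi$.\\

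{\it Step 2: a $p$-adic form of weight $k$.} Let $\rho^R$ and $\chi_v^R$ be the universal objects. Define a multiplicative function $c$ on ideals by
\[
\sum_jc(\mathfrak l^j)Z^j=\det(1-Z\rho^R(\Frob_{\mathfrak l}))^{-1}\qquad(\mathfrak l\nmid Np),
\]
and, for $j>0$, by $c(\mathfrak l^j)=0$ if $\mathfrak l\mid N$ and $c(\mathfrak l^j)=1$ if $\mathfrak l\mid p$. Put
\[
\mathbf f=\sum_{\nu\gg0}c(\nu\OO_F)\prod_{v\mid p}\chi_v^R(\nu)\;q^\nu .
\]

We claim that $x_n(\mathbf f)$ is a classical form. Write $\chi_{v,n}$ and $\delta_{v,n}$ for the local characters at $x_n$. By local-global compatibility at $p$ (see [Sk]), the Kirillov model of $\Pi_{n,v}$ contains
\[
u\longmapsto\chi_{v,n}(u)\,u^{-m_{v,n}}|u|^{1/2}\,1_{\Z_p}(u).
\]
Take this vector at each $v\mid p$. Take the characteristic function of the units at the primes dividing $N$, the spherical vector at the other primes, and the holomorphic vector at infinity. The resulting form has expansion $x_n(\mathbf f)$.

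The conductors of lifts of $\bar\rho$ are bounded away from $p$. So, after replacing $N$ by a power, each of these forms has level $Np^j$ for some $j$. Let $\chi_0\chi_p$ be its character, with $\chi_0$ of modulus $N$ and $\chi_p$ of modulus $p^j$. Put $\psi_N=\prod_{w\mid N}\psi_w$. We compute $a(\lambda)^2-a(\lambda^2)$ from (\ref{hecke}) and from the definition of $\mathbf f$. With global reciprocity, this gives
\[
\chi_0(\lambda)\chi_p(\lambda)\prod_v\sigma_v(\lambda)^{2m_{v,n}}
=\psi(\Frob_\lambda)\prod_v\chi_{v,n}(\lambda)^2
=\psi_N(\lambda)^{-1}\prod_v\delta_{v,n}(\lambda).
\]
Thus $\chi_0=\psi_N^{-1}$. Also, as a function on the Igusa tower, $x_n(\mathbf f)$ has weight character $(u_v)\mapsto\prod u_v\delta_{v,n}(u_v)$.

These characters tend to $u^k$. By the $q$-expansion principle, the functions on the Igusa tower are closed under uniform limits of $q$-expansions [H, Ch.~4]. So $x(\mathbf f)=\sum a(\nu)q^\nu$ is a $p$-adic form of weight $k$ and character $\chi_0$. It is an eigenform for the $T_\lambda$ with $\lambda\nmid Np$, and the last display gives (\ref{match}) in the limit.\\

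{\it Step 3: an eigenform for the $T_v$.} Put
\[
\alpha_v=\prod_{w\mid p}\chi_w(\pi_v)\in\OO^\times,\qquad
\beta_v=\chi_0(\pi_v)\pi_v^{k-1}/\alpha_v .
\]
Write $\nu=\nu_0\prod\pi_v^{n_v}$ with $\nu_0$ prime to $p$. Then $a(\nu)=a(\nu_0)\prod\alpha_v^{n_v}$. Reciprocity gives $\prod_{w\mid p}\psi_w(\pi_v)=\chi_0(\pi_v)$, and therefore
\begin{equation}\label{alpha}
\alpha_v^2=\delta_v(p)\,\chi_0(\pi_v)\,\pi_v^{k-1}/p^{k_v-1}.
\end{equation}
If $k_v\leq2$, condition 2) says that $\delta_v(p)\not\equiv1\pmod\varpi$.

If $k_v=1$, then $\beta_v=\alpha_v/\delta_v(p)$, so $\alpha_v-\beta_v$ is a unit. By condition 3), we may interchange $\chi_v$ and $\chi_v'$ at any set of such places and repeat Steps 1 and 2, with a common $N$. In the $q$-expansion, this only replaces $\alpha_v$ by $\beta_v$ at those places.

If $k_v\geq2$, then $\varpi\mid\beta_v$, so the operator $\sum_j\beta_v^jV_v^j$ converges.

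Take an $\OO$-linear combination of the forms just constructed and apply these operators. We obtain the $p$-adic form
\[
f=\sum_\nu a(\nu_0)\prod_{v\mid p}\frac{\alpha_v^{n_v+1}-\beta_v^{n_v+1}}{\alpha_v-\beta_v}\;q^\nu ,
\]
of weight $k$ and character $\chi_0$. It satisfies $T_vf=(\alpha_v+\beta_v)f$. By (\ref{alpha}), Theorem \ref{classical} applies, so $f$ is classical. It is cuspidal because its weight is not parallel.\\

\section{Galois representations from three triangle groups}

Fix a row of the following table. In each row $p$ splits completely in $F_0$, $e\mid p-1$ and $e'\mid p+1$.
\[
\begin{array}{c|c|c|c|c}
F_0&p&(e,2,e')&D&(a,b,c)\\ \hline
\Q(\sqrt2)&7&(3,2,8)&48&(31,23,41)\\
\Q(\sqrt5)&11&(5,2,4)&40&(31,19,29)\\
\Q(\zeta_7)^+&13&(3,2,7)&84&(55,41,71)
\end{array}
\]

\begin{prop}\label{supply}
Let $F\supset F_0$ be a totally real field in which $p$ splits completely, and let $v_0\mid p$ be a place of $F_0$. Put $k_v=2$ if $v\mid v_0$, and $k_v=1$ otherwise. Then there is an infinite sequence of representations $G_F\to\GL_2(\overline{\Q}_p)$ that satisfy the hypotheses on $\rho$ in Theorem \ref{lifting}. Their projectivizations are pairwise non-conjugate and have Zariski dense image.
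\end{prop}

Remark: The use of rigid local systems to produce Hilbert modular forms goes back to Darmon [Da], and covers like those below are studied in [CV]. The recent papers [GPR] and [M] concern hypergeometric motives defined over totally real fields, whose weights are parallel. Here we descend only the projective representation to $F$, and this allows the weight to vary with the place.\\

Proof: {\it Step 1: the family.} Let $Y=\PP^1\setminus\{0,1,\infty\}$. Consider the smooth models of the curves
\[
y^D=x^a(x-1)^b(x-t),\qquad t\in Y .
\]
They form a smooth proper family over $Y_{\Z[1/D]}$. Let $A_t$ be the part of the Jacobian on which $\mu_D$ acts by primitive characters. Choose an embedding $\Q(\zeta_D)\to\overline{\Q}_p$ above $v_0$. It cuts out of $H^1(A_t)$ a lisse sheaf $\mathcal V$ of rank $2$ on $Y_{F(\zeta_D)}$.

We use the classical formulas for such a family (see [DM]). First, the ratios of the eigenvalues of local monodromy at $0,1,\infty$ are $\zeta^{a+1},\zeta^{b+1},\zeta^{c+1}$, for a primitive $D$-th root of unity $\zeta$. They have orders $e,2,e'$.

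Second, put $H=\{1,a,b,c\}$, which is a subgroup of $(\Z/D)^\times$. Let $Ds(j)$ be the sum of the least positive residues in $jH$. The eigenspace indexed by $j\in(\Z/D)^\times$ has Hodge numbers $s(j)-1$ and $3-s(j)$.

The group $\pm H$ is $\mathrm{Gal}(\Q(\zeta_D)/F_0)$, and $s(\pm1)=2$. Up to sign, the other cosets of $H$ are
\[
\begin{array}{ll}
D=48:&\{5,11,13,19\},\\
D=40:&\{3,7,13,17\},\\
D=84:&\{5,19,23,37\},\ \{11,17,25,31\}.
\end{array}
\]
Each has sum $D$. So, above $v$, the Hodge--Tate weights of $\ad\mathcal V_t$ are $-1,0,1$ if $v\mid v_0$, and $0,0,0$ otherwise.\\

{\it Step 2: monodromy and descent.} Let $r$ be the projective geometric monodromy of $\mathcal V$. Lift the local monodromies at $0$ and $1$ to matrices $g_0,g_1\in\SL_2$. Then $\tr g_1=0$. Put $\xi=\tr g_0$ and $\xi'=\tr g_0g_1$. We have
\[
\tr[g_0,g_1]-2=\xi^2+\xi'^2-4 .
\]
In the three rows this number is conjugate to $\sqrt2-1$, to $2\cos(2\pi/5)$ and to $2\cos(2\pi/7)-1$, respectively. These are units, so the reduction $\bar r$ is irreducible.

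The image of $\bar r$ is generated by two elements of orders $e,e'>2$, so it is not dihedral. These orders also exclude $A_4$, $S_4$ and $A_5$. The squares of the traces of words in $g_0,g_1$ are integer polynomials in $\xi^2$ and $\xi'^2$, so they reduce into $\F_p$. By Dickson's theorem, the image is conjugate to $\PSL_2(\F_p)$ or $\PGL_2(\F_p)$. Since $p\geq7$, the image of $r$ can be neither solvable nor finite. It is therefore Zariski dense.

Conjugation by an element of $\pi_1(Y_F)$ preserves the three local conjugacy classes of $r$, because $F$ contains $\cos(2\pi/e)$ and $\cos(2\pi/e')$. An irreducible pair in $\SL_2$ is determined up to conjugacy by its three traces. Here the traces are $(\pm\xi,0,\pm\xi')$, and both signs can be adjusted by changing the lifts. So each conjugate of $r$ is obtained from $r$ by a unique element of $\PGL_2$. This extends $r$ to a homomorphism
\[
r:\pi_1(Y_F)\longrightarrow\PGL_2(\overline{\Q}_p).
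\]
It agrees with the projectivization of $\mathcal V$ over $F(\zeta_D)$, so it is continuous. Its reduction normalizes the geometric residual image, so it takes values in $\PGL_2(\F_p)$. We write $r_t$ for the specialization at $t$.\\

{\it Step 3: a rational curve.} Let $C\to\PP^1_F$ be the cover given by the action of $\bar r$ on unordered pairs of distinct points of $\PP^1(\F_p)$. It is geometrically connected, of degree $p(p+1)/2$.

An involution fixes $(p+1)/2$ pairs. An element of order greater than $2$ fixes one pair if it lies in a split torus, and none if it lies in a non-split torus. Counting orbits gives the following numbers of geometric points:
\[
\begin{array}{c|c|ccc}
p&\text{degree}&\text{above }0&\text{above }1&\text{above }\infty\\ \hline
7&28&10&16&4\\
11&66&14&36&18\\
13&91&31&49&13
\end{array}
\]
In every row the last three entries add up to the degree plus $2$. So $C$ has genus $0$. Exactly one point $P_0$ above $0$ is unramified. It must be $F$-rational, and hence $C\cong\PP^1_F$.

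Ordered pairs give a double cover $C'\to C$, unramified at $P_0$. An element of the decomposition group at $0$ interchanges the two fixed points of $\bar g_0$ exactly when it inverts $\bar g_0$ in $\PGL_2$. So the fibre of $C'$ over $P_0$ is $\mathrm{Spec}\,F(\mu_e)$.

Let $Q\in C(F)$ lie above $t\in Y(F)$, and let $K$ be the quadratic algebra of $C'$ over $Q$. Then $\bar r_t(G_F)$ normalizes a split torus. If $Q$ is close to $P_0$ at all places above $p$ and $\infty$, then $K$ is a CM field in which $p$ splits completely, and $\bar r_t(G_K)$ lies in the torus. In particular $r_t$ is nontrivial on every complex conjugation.\\

{\it Step 4: the places above $p$.} Fix $v\mid p$. Since $\mu_e\subset F_v$, the image under $\bar r$ of the Galois group of $F_v((t))$ centralizes $\bar g_0$. It lies in a split torus, and is given there by a character $\theta_v\kappa_t$. Here $\theta_v$ is a character of $G_{F_v}$ and $\kappa_t$ is a Kummer character of $t^{1/e}$. This description holds on a punctured \'etale neighbourhood of $0$. It therefore also describes $\bar r_t$ for all sufficiently small $t\in F_v^\times$.

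As $u$ runs over $\Z_p^\times$, the character $\kappa_u$ runs over $e\geq3$ unramified characters. The characters $1,\bar\varepsilon,\bar\varepsilon^{-1}$ are distinct on inertia. So we can fix $u$ with
\begin{equation}\label{generic}
\theta_v\kappa_u\notin\{1,\bar\varepsilon,\bar\varepsilon^{-1}\}.
\end{equation}

Let $\ell\neq p$. The monodromy at $0$ on $H^1(A_t,\Q_\ell)$ has finite order, because on each piece of rank $2$ its eigenvalues are distinct roots of unity. Let $M$ be a common multiple of this order and $e$. Pull the sheaf back along $t=uz^M$. It is lisse on $\mathrm{Spec}\,\Z_p[[z]][1/z]$ and unramified along $z=0$. By purity it extends over $\Z_p[[z]]$. The criterion of N\'eron--Ogg--Shafarevich then shows that $A_t$ has good reduction whenever $t=uz^M$ with $0\neq z\in p\Z_p$.

Since $t$ is a local parameter at $P_0$, the small values $t=uz^M$ define a nonempty open set $\Omega_v\subset C(F_v)$, as close to $P_0$ as we wish. On $\Omega_v$ the representation $\ad r_t$ is crystalline, and its reduction is the direct sum
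\[
\theta_v\kappa_u\oplus1\oplus(\theta_v\kappa_u)^{-1}.
\]

If $v\nmid v_0$, all its Hodge--Tate weights are zero, so $r_t$ is unramified. By (\ref{generic}), the eigenvalues of Frobenius are distinct modulo $\varpi$. Any linear lift of $r_t$ is thus a sum of two characters with unramified, residually nontrivial ratio.

If $v\mid v_0$, the Fontaine--Laffaille module [FL] of the reduction is a sum of three modules of rank one. In a basis adapted to the filtration, the crystalline Frobenius is then $W\cdot\mathrm{diag}(p^{-1},1,p)$, with $W$ invertible and diagonal modulo $\varpi$. The Newton and Hodge polygons agree, so $\ad r_t$ has a stable line whose character $\delta_v$ is an unramified twist of $\varepsilon$. This line is isotropic because $\delta_v^2\neq1$, so it is spanned by a nilpotent matrix. Hence any linear lift of $r_t$ is triangular with $\chi_v/\chi_v'=\delta_v$. By (\ref{generic}), $\bar\delta_v\neq1,\bar\varepsilon$.

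Conditions 2) and 3) of Theorem \ref{lifting} therefore hold on $\Omega_v$.\\

{\it Step 5: specialization.} Let $\Gamma$ be the image under $r$ of the geometric fundamental group of the part of $C$ above $Y$. It is Zariski dense. Its reduction is dihedral, of order at least $p-1$ and prime to $p$.

Let $L\supset F(\zeta_p)$ be a number field. Hilbert's irreducibility theorem for $p$-adic Lie groups [Se, \S10.6] gives $r_t(G_L)\supset\Gamma$ for all $Q\in C(F)$ outside a thin set. The complement of a thin set satisfies weak approximation [E]. So we can also require $Q\in\Omega_v$ for all $v\mid p$, and $Q$ close to $P_0$ at the real places.

By Tate's theorem (see [P]), $r_t$ has a linear lift $\rho$ that is unramified almost everywhere. As $p$ is odd, a twist makes its determinant of finite order. It is totally odd by Step 3. The restriction $\bar\rho|_{G_{F(\zeta_p)}}$ is absolutely irreducible, because its projective image contains the reduction of $\Gamma$.

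Also $\bar\rho=\mathrm{Ind}_K^F\bar\theta$ for some character $\bar\theta$. Take an algebraic Hecke character of $K$ whose infinity type is a CM type, and multiply it by a character of finite order so that it reduces to $\bar\theta$. Its automorphic induction is a cusp form of parallel weight $2$. This form is nearly ordinary because $p$ splits completely in $K$. So condition 1) holds.

Finally, suppose that finitely many $r_t$ have been chosen. Take $L$ to contain the fields cut out by their reductions. The next $\ad\bar r_t$ is semisimple and nontrivial on $G_L$, so the next $r_t$ is conjugate to none of the earlier ones.\\

\section{Existence of infinitely many non-CM newforms}

We can now prove the main result.

\begin{teo}\label{main}
There are infinitely many pairwise twist-inequivalent cuspidal Hilbert newforms without complex multiplication in each of the following cases:\\
1) weight $(2,1)$ over $\Q(\sqrt2)$;\\
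2) weight $(2,1)$ over $\Q(\sqrt5)$;\\
3) weight $(2,1,1)$ over $\Q(\zeta_7)^+$.\\
Each of these forms has a projective $p$-adic Galois representation with Zariski dense image, where $p=7,11,13$ respectively.
\end{teo}

Remark: There is no dimension formula in partial weight one. Jarvis [J] attached Galois representations to such forms when all the weights are odd, but for a long time only CM examples were known. Moy and Specter [MS] found a non-CM example by computer, of weight $(5,1)$ over $\Q(\sqrt5)$. Patrikis [P] discusses the expected link between mixed parity forms and abelian varieties of Mumford's type, and Mudigonda [Mu] has computed spaces of weight $(2,1)$. As far as we know, only finitely many non-CM forms were known up to twist and base change, over all fields and in all partial weights one together.\\

Proof: The three fields have narrow class number $1$. Apply Proposition \ref{supply} with $F=F_0$, and then Theorem \ref{lifting}. We obtain infinitely many cuspidal eigenforms of the stated weight, and we pass to the associated newforms.

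The left side of (\ref{match}) is unchanged by twisting. By the Chebotarev density theorem it determines $\ad\rho$, and hence the projectivization of $\rho$. So the forms are pairwise twist-inequivalent.

A form induced from a quadratic extension has $a(\lambda)=0$ for half of the primes. For our forms these primes have density zero, since the projective image of $\rho$ is Zariski dense. So none of them has complex multiplication.\\

\begin{cor}
Let $F$ be a totally real field obtained from one of the three fields above by a tower of cyclic extensions. Then there are infinitely many twist-inequivalent non-CM newforms of partial weight one over $F$. This applies to $\Q(\zeta_m)^+$ whenever $m$ is divisible by $5$, $7$ or $8$.
\end{cor}

Proof: Apply cyclic base change [L] to the forms of Theorem \ref{main}. Their projective images stay Zariski dense, so the base changes are cuspidal and non-CM. A projective representation with Zariski dense image is determined by its restriction to any open subgroup. The base changes therefore remain twist-inequivalent.\\

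Remark: Two questions are not settled here. The first is whether infinitely many non-CM forms exist when all the weights are odd, as in [MS]. Abelian varieties give only the weights $1$ and $2$, so our construction does not reach that case. The second is whether every totally real field other than $\Q$ carries a non-CM form of partial weight one.

\section{Bibliography}

\noindent
[AG] Andreatta, F., Goren, E., {\it Hilbert modular forms: mod $p$ and $p$-adic aspects}, Mem. Amer. Math. Soc. {\bf 173} (2005)\\[4pt]
{}[B] B\"ockle, G., {\it Presentations of universal deformation rings}, in $L$-functions and Galois representations, LMS Lecture Notes {\bf 320} (2007)\\[4pt]
{}[BLGGT] Barnet-Lamb, T., Gee, T., Geraghty, D., Taylor, R., {\it Potential automorphy and change of weight}, Ann. of Math. {\bf 179} (2014)\\[4pt]
{}[BT] Buzzard, K., Taylor, R., {\it Companion forms and weight one forms}, Ann. of Math. {\bf 149} (1999)\\[4pt]
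{}[C] Calegari, F., {\it Non-minimal modularity lifting in weight one}, J. reine angew. Math. {\bf 740} (2018)\\[4pt]
{}[CV] Clark, P., Voight, J., {\it Algebraic curves uniformized by congruence subgroups of triangle groups}, Trans. Amer. Math. Soc. {\bf 371} (2019)\\[4pt]
{}[Da] Darmon, H., {\it Rigid local systems, Hilbert modular forms, and Fermat's last theorem}, Duke Math. J. {\bf 102} (2000)\\[4pt]
{}[DLP] Demb\'el\'e, L., Loeffler, D., Pacetti, A., {\it Non-paritious Hilbert modular forms}, Math. Z. {\bf 292} (2019)\\[4pt]
{}[DM] Deligne, P., Mostow, G., {\it Monodromy of hypergeometric functions and non-lattice integral monodromy}, Publ. Math. IH\'ES {\bf 63} (1986)\\[4pt]
{}[E] Ekedahl, T., {\it An effective version of Hilbert's irreducibility theorem}, S\'eminaire de Th\'eorie des Nombres, Paris 1988--1989\\[4pt]
{}[FL] Fontaine, J.-M., Laffaille, G., {\it Construction de repr\'esentations $p$-adiques}, Ann. Sci. \'Ecole Norm. Sup. {\bf 15} (1982)\\[4pt]
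{}[GPR] Golfieri Madriaga, F., Pacetti, A., Rodriguez Villegas, F., {\it On rank $2$ hypergeometric motives}, arXiv:2603.17978\\[4pt]
{}[H] Hida, H., {\it $p$-adic automorphic forms on Shimura varieties}, Springer (2004)\\[4pt]
{}[J] Jarvis, F., {\it On Galois representations associated to Hilbert modular forms}, J. reine angew. Math. {\bf 491} (1997)\\[4pt]
{}[K] Kassaei, P., {\it Modularity lifting in parallel weight one}, J. Amer. Math. Soc. {\bf 26} (2013)\\[4pt]
{}[KW] Khare, C., Wintenberger, J.-P., {\it Serre's modularity conjecture (II)}, Invent. Math. {\bf 178} (2009)\\[4pt]
{}[L] Langlands, R., {\it Base change for $\GL(2)$}, Ann. of Math. Studies {\bf 96} (1980)\\[4pt]
{}[M] {\it On modularity of totally real rank $2$ hypergeometric motives and Darmon's program}, arXiv:2612.18507\\[4pt]
{}[MS] Moy, R., Specter, J., {\it There exist non-CM Hilbert modular forms of partial weight $1$}, Int. Math. Res. Not. (2015)\\[4pt]
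{}[Mu] Mudigonda, A., {\it Computing Hilbert modular forms of nonparitious weight}, preprint\\[4pt]
{}[P] Patrikis, S., {\it Variations on a theorem of Tate}, Mem. Amer. Math. Soc. {\bf 258} (2019)\\[4pt]
{}[PS] Pilloni, V., Stroh, B., {\it Surconvergence, ramification et modularit\'e}, Ast\'erisque {\bf 382} (2016)\\[4pt]
{}[R] Rapoport, M., {\it Compactifications de l'espace de modules de Hilbert--Blumenthal}, Compositio Math. {\bf 36} (1978)\\[4pt]
{}[Se] Serre, J.-P., {\it Lectures on the Mordell--Weil theorem}, Vieweg (1989)\\[4pt]
{}[Sk] Skinner, C., {\it A note on the $p$-adic Galois representations attached to Hilbert modular forms}, Doc. Math. {\bf 14} (2009)

\end{document}
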